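# Hamiltonian graphs of minimum degree three have linearly many cycle lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex Hamiltonian graph of minimum degree at least 3 has cycles of at least $cn$ different lengths, where $c>0$ is an absolute constant. This proves a 1999 conjecture of Jacobson and Lehel and its strengthening by Verstraëte. The best previous bound, due to Bucić, Gishboliner and Sudakov, was $n^{1-o(1)}$. More generally, if $m$ vertices of a cycle are incident with chords, then there are at least $cm$ cycle lengths. The proof transfers the $\theta$-necklace argument of Lyngsie and Merker from $\mathbb Z/k\mathbb Z$ to $\mathbb Z$, using the Plünnecke–Ruzsa inequality.

## 1. Introduction

All graphs are finite and simple. In 1999, Jacobson and Lehel conjectured that, for $k\ge3$, every $k$-regular Hamiltonian graph on $n$ vertices has $\Omega(n)$ different cycle lengths (see [2]). Verstraëte [9] conjectured that the same holds for all Hamiltonian graphs of minimum degree at least 3.

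### Previous results

Gould, Jacobson and Pfender proved a lower bound of $\Omega(\sqrt n)$ for regular graphs (see [2]). Milans, Pfender, Rautenbach, Regen and West [5] showed that a Hamilton cycle with $p$ chords yields at least $(1-o(1))\sqrt p$ cycle lengths. The best known bound for both conjectures is due to Bucić, Gishboliner and Sudakov [2], who obtained
$$\Omega\!\left(n\big/2^{6\sqrt{\log n\log\log n}}\right)$$
lengths. See [10] for a recent account of the two conjectures.

### New results

We prove both conjectures.

**Theorem 1.** *Every $n$-vertex Hamiltonian graph of minimum degree at least 3 has cycles of at least $2^{-50}n$ different lengths.*

A *chord* of a path or cycle $H$ in a graph $G$ is an edge of $G$ that has both ends in $V(H)$ and is not an edge of $H$. Theorem 1 is a special case of the following statement, which has no degree hypothesis.

**Theorem 2.** *Let $C$ be a cycle in a graph $G$, and suppose that $m$ vertices of $C$ are incident with chords of $C$. Then, for every edge $e$ of $C$, the graph $G[V(C)]$ contains cycles through $e$ of at least $2^{-50}m$ different lengths.*

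The bound does not depend on the length $n$ of $C$. It is optimal up to the constant for all $n\ge m\ge4$: subdividing one edge of $K_m$ repeatedly gives a Hamiltonian graph with at most $2m$ cycle lengths. Since $p$ chords have at least $\sqrt{2p}$ ends, Theorem 2 also contains the bound of [5], up to the constant.

We deduce Theorem 2 from a statement about paths. For a path $P$ in $G$ with ends $x$ and $y$, define:

- $m(P)$, the number of vertices incident with a chord of $P$;
- $L(P)$, the set of lengths of $x$–$y$ paths in $G[V(P)]$.

**Theorem 3.** *Every path $P$ in a graph satisfies $|L(P)|\ge 2^{-50}m(P)$.*

We have not tried to optimise the constant, and its best value remains open. It is at most $1/6$, since Jacobson and Lehel constructed cubic Hamiltonian graphs with $n/6+3$ cycle lengths (see [2]).

### The method

Lyngsie and Merker [4] proved that, for odd $k$, every large 3-connected cubic graph has cycles of all lengths modulo $k$. Their key device [4, Lemma 2.3] is a *necklace* whose beads are $\theta$-graphs placed in series, so that their path lengths add. Each bead can be traversed in four ways. Nothing is known about the four lengths individually, but a signed sum of them is known exactly. Modulo $k$, a minus sign can be simulated by $k-1$ beads of the same type, which the pigeonhole principle provides.

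We carry this idea over to the integers in three steps.

1. We extend the four traversals of a $\theta$-graph to a path with many chords. A signed sum of their lengths shows that $S=L(P)$ satisfies $|S+S+S-S|\ge m(P)/4$ (Section 3).
2. Unless $P$ has many pairwise noncrossing chords, we reroute it to contain two beads in series. Each bead retains a constant fraction of $m(P)$ (Sections 4 and 5).
3. We apply induction to one bead and the signed-sum bound to the other. The Plünnecke–Ruzsa inequality handles the minus sign. The inductive bound enters with exponent $3/4$, so the constant losses do not accumulate (Section 6).

The idea of rerouting a Hamilton cycle into pieces and adding their sets of lengths is also central to [2], as is the distinction between parallel and interlacing families of chords. The argument there builds lengths one scale at a time and loses a polylogarithmic factor at each scale. Our argument does not use scales.

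## 2. Preliminaries

The only external result we use is the Plünnecke–Ruzsa inequality [7, 8]; see Petridis [6] for a short proof. Write $kS$ for the $k$-fold sumset $S+\dots+S$.

**Theorem 4 (Plünnecke–Ruzsa).** *Let $Z$ and $S$ be finite nonempty subsets of an abelian group with $|Z+S|\le K|Z|$. Then $|kS-lS|\le K^{k+l}|Z|$ for all positive integers $k,l$.*

Taking $k=3$, $l=1$ and $K=|Z+S|/|Z|$ gives
$$|Z+S|^4\ \ge\ |Z|^3\,|S+S+S-S|. \tag{1}$$

We write $|P|$ for the number of edges of a path $P$. When one path $P$ is under discussion, we label its vertices $0,1,\dots,N$ in order and write $[a,b]$ for the subpath from $a$ to $b$.

A chord $ab$ with $a<b$ has *left end* $a$ and *right end* $b$, and it *covers* the edges of $[a,b]$. Note that $b-a\ge2$. Chords $ab$ and $a'b'$ *cross* if $a<a'<b<b'$ or $a'<a<b'<b$. In particular, chords with a common end do not cross. Let $\nu(P)$ be the largest size of a set of pairwise noncrossing chords of $P$.

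**Lemma 5.** $|L(P)|\ge\nu(P)+1$.

*Proof.* List $\nu(P)$ pairwise noncrossing chords $ab$ in nondecreasing order of $b-a$. Starting from $P$, take these chords in turn, and replace the $a$–$b$ subpath of the current path by the edge $ab$.

The current path always visits its vertices in increasing order. When $ab$ is considered, neither $a$ nor $b$ has been deleted. Indeed, a chord whose interval contains $a$ or $b$ in its interior either crosses $ab$ or has a strictly longer interval. The edge $ab$ is not yet in the path, so each replacement strictly decreases the length. ∎

## 3. A four-path identity

For a set $F$ of chords of $P$, let $u(F)$ be the number of edges of $P$ covered by no member of $F$, and put
$$w(F)=u(F)+|F|.$$
Call $F$ *irredundant* if each of its members covers an edge that no other member covers. Such families are closely related to the vines used in [1].

**Lemma 6.** *Let $S=L(P)$. If $F$ is irredundant, then $2w(F)\in S+S+S-S$.*

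*Proof.* If $F$ is empty, then $w(F)=|P|\in S$ and the claim is clear. Otherwise, no member of $F$ has its interval contained in that of another. So we can write $F=\{a_1b_1,\dots,a_tb_t\}$ with
$$a_1<\dots<a_t,\qquad b_1<\dots<b_t .$$
Moreover $b_i<a_{i+2}$, since otherwise chords $i$ and $i+2$ would together cover $[a_{i+1},b_{i+1}]$. Hence each edge of $P$ is covered at most twice, and an edge covered twice is covered by consecutive chords.

The intervals $[a_i,b_i]$ with $i$ odd are pairwise disjoint. Replacing each of them by its chord gives a $0$–$N$ path $P_{\rm odd}$. Define $P_{\rm even}$ in the same way.

Next, let $J_0=[0,a_1]$ and $J_t=[b_t,N]$. For $0<i<t$, let $J_i$ be the subpath of $P$ from $b_i$ to $a_{i+1}$. It may run in either direction or be a single vertex. By the inequalities above, each $J_i$ lies strictly to the left of $J_{i+1}$. Therefore
$$R=J_0,\ a_1b_1,\ J_1,\ a_2b_2,\ \dots,\ a_tb_t,\ J_t$$
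is a $0$–$N$ path. The edges of $P$ that it uses are exactly those covered zero times or twice.

The following table counts the occurrences of each edge.

| Type of edge | In $P_{\rm odd}$ and $P_{\rm even}$ together | In $R$ | In $P$ |
|---|:-:|:-:|:-:|
| Edge of $P$, not covered | 2 | 1 | 1 |
| Edge of $P$, covered once | 1 | 0 | 1 |
| Edge of $P$, covered twice | 0 | 1 | 1 |
| Chord in $F$ | 1 | 1 | 0 |

It follows that
$$|P_{\rm odd}|+|P_{\rm even}|+|R|-|P|=2u(F)+2|F|=2w(F).$$
All four lengths on the left belong to $S$. ∎

If $F$ consists of two crossing chords, then these four paths are the four traversals of a $\theta$-graph considered in [4], combined here with different signs.

**Lemma 7.** *If $S=L(P)$, then $|S+S+S-S|\ge m(P)/4$.*

*Proof.* Let $r_1<\dots<r_\rho$ be the vertices that are right ends of chords. Reversing $P$ if necessary, we may assume that $\rho\ge m(P)/2$.

For $0\le p\le N$, let $g(p)$ be the minimum of $w(F)$ over all sets $F$ of chords with both ends in $[0,p]$. A minimising set is irredundant, since deleting a redundant chord decreases $w$. By Lemma 6,
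$$2g(p)\in S+S+S-S\qquad\text{for every }p.$$

Suppose that $b\ge p+2$ is the right end of a chord $ab$. Add this chord to a set attaining $g(p)$. The number of chords increases by one, and both edges of $[b-2,b]$ become newly covered. Thus $g(b)\le g(p)-1$.

Since $r_{j+2}\ge r_j+2$, we obtain $g(r_1)>g(r_3)>g(r_5)>\cdots$. So $g$ takes at least $\rho/2\ge m(P)/4$ values. ∎

## 4. Rerouting between two paths

In this section $A$ and $B$ are vertex-disjoint paths in $G$. Each is oriented, so its vertices are linearly ordered from a *first* vertex to a *last* vertex.

A *rung* is an edge $e$ with one end $a(e)$ in $A$ and the other end $b(e)$ in $B$. Rungs may share ends. We partially order the rungs by
$$e\le f\quad\Longleftrightarrow\quad a(e)\le a(f)\ \text{ and }\ b(e)\le b(f).$$
The words *chain* and *comparable* always refer to this order, which is symmetric in $A$ and $B$. For a set $E$ of rungs, let $h(E)$ be the largest size of a chain in $E$. We also write
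$$e\lhd f\quad\Longleftrightarrow\quad a(e)<a(f)\ \text{ and }\ b(e)>b(f).$$
The relation $\lhd$ is a strict partial order. Two rungs $e,f$ are incomparable exactly when $e\lhd f$ or $f\lhd e$.

The next two lemmas turn a constant fraction of the rungs into chords, provided that there is no long chain.

**Lemma 8.** *Let $E$ be a nonempty set of rungs. Then $G[V(A)\cup V(B)]$ contains a path $R$ from the first vertex of $A$ to the last vertex of $B$ such that at least $(|E|-h(E))/4$ members of $E$ are chords of $R$.*

*Proof.* Let $K$ be the set of $\lhd$-maximal members of $E$. It is a chain, so $|K|\le h(E)$. If $K=E$, follow $A$ to any rung, traverse that rung, and follow $B$ to its last vertex. So assume that $K\ne E$.

Choose an inclusion-minimal set $D\subseteq K$ such that every $f\in E\setminus K$ satisfies $f\lhd p$ for some $p\in D$. This is possible because $K$ itself has this property.

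No two members of $D$ share an end. If two did, we could name them $p,p'$ so that $a(p)\ge a(p')$ and $b(p)\le b(p')$. Then $f\lhd p'$ would imply $f\lhd p$, and $p'$ could be deleted. Hence $D=\{p_1,\dots,p_t\}$, where $t\ge1$, $p_i=a_ib_i$, and
$$a_1<\dots<a_t\ \text{ on }A,\qquad b_1<\dots<b_t\ \text{ on }B.$$
Let $a_0,b_0$ be the first vertices of $A,B$, and let $a_{t+1},b_{t+1}$ be their last vertices. For $0\le i\le t$, let $A_i$ be the subpath of $A$ from $a_i$ to $a_{i+1}$, and define $B_i$ likewise.

Put $R_0=A_0$ and $R_t=B_t$. For $0<i<t$, choose $R_i\in\{A_i,B_i\}$ uniformly and independently at random. Concatenate $R_0,\dots,R_t$, inserting the rung $p_i$ whenever $R_{i-1}$ and $R_i$ lie on different sides. This gives a path $R$ with the required ends. It uses no rung outside $D$.

Let $f\in E\setminus K$, and choose $k$ with $f\lhd p_k$. Then $a(f)\in V(A_i)$ and $b(f)\in V(B_j)$ for some $0\le i<k\le j\le t$. With probability at least $1/4$ we have both $R_i=A_i$ and $R_j=B_j$, and then $f$ is a chord of $R$. So the expected number of members of $E$ that are chords of $R$ is at least $|E\setminus K|/4$. ∎

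A *linkage* for $(A,B)$ is a pair of vertex-disjoint paths in $G[V(A)\cup V(B)]$ that join the two first vertices of $A$ and $B$ to the two last vertices, with either pairing.

**Lemma 9.** *For every set $E$ of rungs, there is a linkage for $(A,B)$ such that at least $|E|/64-h(E)$ members of $E$ are chords of one or the other of its two paths.*

*Proof.* Put $h=h(E)$. Let $\Gamma$ be the graph on $E$ in which two rungs are adjacent if they are incomparable. We use the following observation.

> $(\ast)$ Let $X,Y\subseteq E$ be disjoint sets that induce connected subgraphs of $\Gamma$, with no edge of $\Gamma$ between them. Then either every member of $X$ is below every member of $Y$, or every member of $X$ is above every member of $Y$.

Indeed, by transitivity, a rung comparable with both ends of an edge of $\Gamma$ is below both or above both. So the direction of the comparison between $e\in X$ and $f\in Y$ does not change when $e$ moves along an edge of $\Gamma[X]$ or $f$ moves along an edge of $\Gamma[Y]$.

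**Step 1: clusters.** We begin with the standard fact that a connected incomparability graph has a dominating shortest path (cf. [3]).

In a component of $\Gamma$, choose a minimal element and a maximal element of that component, and let $v_0\dots v_k$ be a shortest path in $\Gamma$ from the former to the latter. Every other vertex of the component has a neighbour on this path. Otherwise, by $(\ast)$, it would lie below $v_0$ or above $v_k$.

We can therefore partition the component into sets $W_0,\dots,W_k$, where $W_i$ consists of $v_i$ and some of its neighbours. Since the path is shortest, no edge joins $W_i$ to $W_j$ when $|i-j|\ge4$. Keep the sets $W_i$ whose indices lie in one residue class modulo 4, chosen so that they contain at least a quarter of the component. Call each kept set $W_i$ a *cluster*, with *centre* $v_i$.

Do this in every component. The clusters contain at least $|E|/4$ rungs in total. Each cluster induces a connected subgraph of $\Gamma$, and no edge joins two clusters. By $(\ast)$, the clusters can be linearly ordered so that every member of an earlier cluster is below every member of a later one. Their centres form a chain, so there are at most $h$ clusters.

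**Step 2: disjoint regions.** Discard the clusters of size one. In a remaining cluster with centre $p$, every other member $f$ satisfies $f\lhd p$ or $p\lhd f$. Keep the larger of these two classes.

This gives centres $p_1,\dots,p_s$ and corresponding nonempty sets $F_1,\dots,F_s$, listed in the order of their clusters, with
$$\sum_{i=1}^s|F_i|\ge\frac12\left(\frac{|E|}4-h\right),\qquad \sum_{i=1}^s h(F_i)\le h. \tag{2}$$
The second inequality holds because a union of chains, one from each $F_i$, is a chain.

Let $A_i$ and $B_i$ be the minimal subpaths of $A$ and $B$ containing the ends of the rungs in $F_i\cup\{p_i\}$. Each has at least one edge, since $p_i$ is incomparable with a member of $F_i$. The path $A_i$ ends no later than $A_{i+1}$ begins, and the same holds on $B$. Thus the paths $A_i,B_i$ with indices of one parity are pairwise vertex-disjoint. Choose a parity class $I\subseteq\{1,\dots,s\}$ with
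$$\sum_{i\in I}|F_i|\ge\frac{|E|}{16}-\frac h4. \tag{3}$$

**Step 3: rerouting.** Fix $i\in I$, and suppose first that $f\lhd p_i$ for all $f\in F_i$. Then $p_i$ joins the first vertex of $B_i$ to the last vertex of $A_i$, and no member of $F_i$ meets either of these vertices.

Apply Lemma 8 to the paths $A_i-a(p_i)$ and $B_i-b(p_i)$ and the set $F_i$. We obtain a path from the first vertex of $A_i$ to the last vertex of $B_i$, with at least $(|F_i|-h(F_i))/4$ chords from $F_i$. This path and the edge $p_i$ form a linkage for $(A_i,B_i)$. If instead $p_i\lhd f$ for all $f\in F_i$, the same argument applies with $A$ and $B$ interchanged.

Now replace $(A_i,B_i)$ by its linkage for every $i\in I$. These regions are disjoint and occur in the same order on $A$ and on $B$, so the result is a linkage for $(A,B)$. A chord of a subpath is also a chord of the whole path. By (2) and (3), the number of chords obtained from $E$ is at least
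$$\frac14\sum_{i\in I}\bigl(|F_i|-h(F_i)\bigr)\ \ge\ \frac14\left(\frac{|E|}{16}-\frac h4-h\right)\ \ge\ \frac{|E|}{64}-h.$$
This proves the lemma. ∎

## 5. A necklace with two beads

Put $\varepsilon=2^{-12}$.

**Lemma 10.** *Let $P$ be an $x$–$y$ path with $m(P)>0$ and $\nu(P)\le\varepsilon\, m(P)$. Then $G[V(P)]$ contains an $x$–$y$ path $Q$ with vertex-disjoint subpaths $Q_1,Q_2$ such that*
$$m(Q_1)\ge\varepsilon\, m(P)\qquad\text{and}\qquad m(Q_2)\ge\varepsilon\, m(P).$$

*Proof.* Write $m=m(P)$ and $\nu=\nu(P)$, so $\nu\ge1$. By symmetry we may assume that $x=0$, $y=N$, and at least $m/2$ vertices are right ends of chords. Choose one chord for each right end, and let $F$ be the set of chosen chords. Throughout the proof, "left" and "right" refer to $P$. We use three facts.

**(a)** If $t$ members of $F$ are chords of a path $R$, then $m(R)\ge t$, because their right ends are distinct.

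**(b)** Every vertex is incident with at most $\nu$ members of $F$, because chords with a common end do not cross.

**(c)** Let $A,B$ be disjoint subpaths of $P$, one oriented to the right and the other to the left. If $E\subseteq F$ is a set of rungs between them, then $h(E)\le\nu$. Indeed, comparable rungs have nested intervals, so they do not cross.

For sets $U,V$ of vertices, write $U<V$ if every vertex of $U$ is strictly to the left of every vertex of $V$. For $E\subseteq F$, let $\ell(E)$ and $r(E)$ be its sets of left and right ends.

Split $F$ as evenly as possible into sets $F_1,F_2$ with $r(F_1)<r(F_2)$. Both have size at least $m/4-1/2\ge m/4-2\nu$.

We shrink these sets by the following operation. For each $i\in\{1,2\}$, designate either the left end of every chord in $F_i$ or the right end of every chord in $F_i$. Let $\mu_i$ be a median of the designated ends, counted with multiplicity. If $\mu_1\le\mu_2$, keep the chords of $F_1$ whose designated end is less than $\mu_1$ and the chords of $F_2$ whose designated end is greater than $\mu_2$. If $\mu_2<\mu_1$, do the same with the indices interchanged. Afterwards, one set of designated ends lies strictly to the left of the other. By (b), at least $|F_i|/2-\nu$ members of $F_i$ remain.

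Apply this operation first to the right ends of $F_1$ and the left ends of $F_2$. Then apply it to the left ends of both sets. The resulting sets, still called $F_1$ and $F_2$, satisfy
$$|F_1|,\ |F_2|\ \ge\ \frac m{16}-2\nu\ \ge\ \varepsilon m>0. \tag{4}$$
We still have $r(F_1)<r(F_2)$, and at least one of the following three cases holds.

**Case 1: $r(F_1)<\ell(F_2)$.** Take $Q=P$, and let $Q_i$ be the minimal subpath of $P$ containing the ends of the chords in $F_i$. These subpaths are disjoint. The conclusion follows from (a) and (4).

**Case 2: $\ell(F_2)<\ell(F_1)$.** Let $Q_1$ be the minimal subpath of $P$ containing the ends of the chords in $F_1$. Then $m(Q_1)\ge\varepsilon m$ and
$$\ell(F_2)<V(Q_1)<r(F_2).$$
Let $A$ and $B$ be the components of $P-V(Q_1)$ containing $x$ and $y$, respectively. Orient both towards $Q_1$. The members of $F_2$ are rungs between them, and $h(F_2)\le\nu$ by (c).

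Apply Lemma 9 to $F_2$. The two paths of the resulting linkage start at $x$ and $y$. They end at the two vertices of $P-V(Q_1)$ adjacent along $P$ to the ends of $Q_1$. With either pairing, joining them through $Q_1$ gives an $x$–$y$ path $Q$. By (a) and (4), one of the two linkage paths, which we call $Q_2$, satisfies
$$m(Q_2)\ \ge\ \frac12\left(\frac{|F_2|}{64}-\nu\right)\ \ge\ 2^{-11}m-\nu\ \ge\ \varepsilon m .$$

**Case 3: $\ell(F_1)<\ell(F_2)<r(F_1)<r(F_2)$.** Delete three edges of $P$ to obtain four subpaths $A_1,A_2,B_1,B_2$, in this order from left to right, with $\ell(F_i)\subseteq V(A_i)$ and $r(F_i)\subseteq V(B_i)$. Orient $A_1$ and $B_2$ to the right, and orient $A_2$ and $B_1$ to the left. By (c), the set $F_i$ of rungs between $A_i$ and $B_i$ has $h(F_i)\le\nu$.

Applying Lemma 8 to each pair $(A_i,B_i)$ gives two disjoint paths:

- a path $Q_1$ in $G[V(A_1)\cup V(B_1)]$ from $x$ to the leftmost vertex of $B_1$;
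- a path $Q_2$ in $G[V(A_2)\cup V(B_2)]$ from the rightmost vertex of $A_2$ to $y$.

The edge of $P$ between $A_2$ and $B_1$ joins them into an $x$–$y$ path $Q$. By (a) and (4), for $i=1,2$ we have
$$m(Q_i)\ \ge\ \frac{|F_i|-\nu}4\ \ge\ \frac m{64}-\nu\ \ge\ \varepsilon m .$$
This completes the proof. ∎

## 6. Proofs of the theorems

*Proof of Theorem 3.* Put $c=\varepsilon^4/4=2^{-50}$. We fix $G$ and use induction on the number of vertices of $P$. Write $m=m(P)$.

If $m=0$, there is nothing to prove. If $\nu(P)>\varepsilon m$, then Lemma 5 gives $|L(P)|>\varepsilon m\ge cm$.

Otherwise, take $Q,Q_1,Q_2$ from Lemma 10, and put $Z=L(Q_1)$ and $S=L(Q_2)$. In $Q$, we may replace each $Q_i$ by any path in $G[V(Q_i)]$ with the same ends. The result is a path in $G[V(P)]$ with the same ends as $P$. Hence $L(P)$ contains a translate of $Z+S$.

The path $Q_1$ has fewer vertices than $P$, so the induction hypothesis gives
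$$|Z|\ge c\,m(Q_1)\ge c\,\varepsilon m .$$
Lemma 7, applied to $Q_2$, gives
$$|S+S+S-S|\ge\frac{m(Q_2)}4\ge\frac{\varepsilon m}4 .$$
By (1),
$$|L(P)|^4\ \ge\ |Z+S|^4\ \ge\ (c\,\varepsilon m)^3\cdot\frac{\varepsilon m}4\ =\ c^3\cdot\frac{\varepsilon^4}4\cdot m^4\ =\ (cm)^4 .$$
Thus $|L(P)|\ge cm$. ∎

*Proof of Theorem 2.* Apply Theorem 3 to the path $P=C-e$ in the graph $G-e$. The chords of $P$ in $G-e$ are exactly the chords of $C$ in $G$, so $m(P)=m$. We obtain paths of at least $2^{-50}m$ different lengths between the ends of $e$ in $G[V(C)]-e$. Adding $e$ to each of them gives the required cycles. ∎

*Proof of Theorem 1.* If the minimum degree is at least 3, then every vertex is incident with a chord of any given Hamilton cycle. Apply Theorem 2 with $m=n$. ∎

For regular graphs, which are the setting of the Jacobson–Lehel conjecture, a sufficiently long cycle can replace the Hamilton cycle.

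**Corollary 11.** *Let $k\ge3$. If a $k$-regular graph on $n$ vertices has a cycle of length $t$, then it has at least $2^{-50}(4t-3n)$ different cycle lengths.*

*Proof.* A vertex of the cycle that is incident with no chord sends $k-2$ edges to the $n-t$ vertices outside the cycle. So there are at most $k(n-t)/(k-2)\le3(n-t)$ such vertices. Apply Theorem 2 with $m\ge t-3(n-t)$. ∎
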